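\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand\dfn{\textbf}
\newcommand\ZZ{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\kk{\Bbbk}
\newcommand\zz{\mathbf z}
\newcommand\KK{\mathbf K}
\newcommand\CC{\mathbf C}
\newcommand\OO{\mathcal O}
\newcommand\LL{\mathcal L}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\rank{\operatorname{rank}}
\newcommand\mat[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Characteristic-free resolutions]{Characteristic-free resolutions of
determinantal ideals and of matrix Schubert varieties}
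\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct explicit equivariant free resolutions, over the integers, of the
ideals of minors of any size in a generic or generic symmetric matrix, and of
the ideals of Pfaffians of any size. Each has length equal to the codimension,
and its terms are direct sums of tensor products of exterior powers. This
answers a problem going back to Eagon--Northcott and Buchsbaum--Rim, once
minimality is given up, as Hashimoto showed it must be.

We then do the same for every Schubert determinantal ideal, and so for every
Schubert variety in the variety of complete flags. The Euler characteristics
are the double Grothendieck polynomials, which Knutson, Miller, and Yong
studied by Gr\"obner degeneration.

The method is to realize a determinantal variety of codimension $c$ as the
locus where cohomology jumps on an auxiliary space of dimension $c$.
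\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction and statement of results}

Ideals of minors are defined over $\ZZ$, and much is known about them
uniformly in the characteristic. For example, the Gr\"obner degenerations of
\cite{KM} and \cite{KMY} express the numerators of their Hilbert series as
alternating sums, over pipe dreams or over flagged set-valued tableaux. Such a
numerator is the Euler characteristic of a free resolution, but the
degenerations do not exhibit one. In characteristic zero, resolutions are found
by applying Bott's theorem on a desingularization \cite{Las,Wey}. That theorem
fails over~$\ZZ$.

The purpose of this paper is to write down resolutions over $\ZZ$, of the
shortest possible length, first for the three classical families of
determinantal ideals and then for all Schubert determinantal ideals. We start by
describing the problem and the results.

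\subsection{Resolutions over the integers}

Let $\varphi:F\to E$ be a generic map between free modules of ranks $n$ and
$m$, and let $I_{r+1}$ be the ideal of its minors of size $r+1$. It is perfect
of codimension $(m-r)(n-r)$ \cite{HE}. For maximal minors, resolutions over any
ring were given by Eagon and Northcott \cite{EN} and by Buchsbaum and Rim
\cite{BR}. Submaximal minors were treated in \cite{GN,ABW}. Lascoux \cite{Las}
found the minimal resolution for all $r$ in characteristic zero; see
\cite{JPW} for symmetric and alternating matrices.

Buchsbaum's program of finding a characteristic-free counterpart for all $r$
met an obstruction: the Betti numbers depend on the characteristic
\cite{Has90}, so in general no minimal resolution over $\ZZ$ exists. Hashimoto
\cite{Has00} later proved that $I_{r+1}$ has an equivariant resolution of
optimal length by tilting modules, which he called a resolution \emph{of
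Buchsbaum--Rim type}. This is the earlier result closest to the next theorem.
It is an existence theorem, proved by approximation, and as far as we know no
such resolution has been exhibited for general~$r$.

\begin{Theorem*}
Let $0\le r<\min(m,n)$, $a=m-r$, $b=n-r$, and $\mu=(0^b,r^a)\in\ZZ^{a+b}$. Over
$\ZZ$, the quotient by $I_{r+1}$ has a $GL(F)\times GL(E)$-equivariant free
resolution of length $ab$ with terms
\begin{equation}\label{eq:terms}
 \KK_i=\bigoplus_{\Sigma,\nu}\ \bigotimes_{s\in\Sigma}
 \Lambda^{r-\mu_s-\sum_t\nu_{st}}F\ \otimes\
 \bigotimes_{t\notin\Sigma}\Lambda^{\mu_t-\sum_s\nu_{st}}E^* .
\end{equation}
Here $\Sigma$ runs over the $a$-element subsets of $\{1,\dots,a+b\}$ with exactly
$i$ pairs $s<t$ such that $s\in\Sigma$ and $t\notin\Sigma$. The array
$(\nu_{st})_{s\in\Sigma,t\notin\Sigma}$ consists of integers, with
$\nu_{st}<0$ if and only if $s<t$. The differentials are dual to the residue maps
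between Schubert cells in the Grassmannian of $a$-dimensional quotients of
$\ZZ^{a+b}$.

Minors of a symmetric matrix and Pfaffians are resolved in the same way, using a
spinor variety and a Lagrangian Grassmannian, respectively.
\end{Theorem*}

This is Theorem~\ref{thm:classical}. For $a=1$, formula \eqref{eq:terms} gives
the terms of the generalized Koszul complex of \cite{BR}.

Three known ideas enter. The complex is one weight space of Kempf's
Grothendieck--Cousin complex \cite{Kem}. The bundle on the Grassmannian is
built from an exterior algebra with two commuting group actions, as in skew Howe
duality \cite{How}. Finally, Enright and Hunziker \cite{EH} found a
correspondence, in characteristic zero, between the resolutions of these ideals
and the BGG resolutions of finite-dimensional representations of smaller groups.

\subsection{Matrix Schubert varieties}\label{sub:schub}

Let $\zz=(z_{pq})$ be the generic $n\times n$ matrix. For $\pi\in S_n$, set
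$r^\pi_{pq}=\#\{i\le p\mid\pi(i)\le q\}$. The \dfn{Schubert determinantal
ideal} $I_\pi$ is generated by the minors of size $1+r^\pi_{pq}$ in the
northwest $p\times q$ corner of $\zz$, for all $p$ and $q$. Over a field it is
prime of codimension $\ell(\pi)$ \cite{Ful92}, and its zero set is the
\dfn{matrix Schubert variety} $\overline X_\pi$. The one-sided ladder
determinantal ideals of \cite{KMY} are the case of vexillary~$\pi$.

Let $F_q$ be the span of the first $q$ basis vectors in the source of $\zz$,
and let $E_p$ be the quotient of the target given by the first $p$ coordinates.
Thus $F_q\to E_p$ is the northwest $p\times q$ corner.

\begin{Theorem*}
For every $\pi\in S_n$, the ring $\ZZ[\zz]/I_\pi$ has an explicit free
resolution $\KK^\pi$ of length $\ell(\pi)$, natural in the two flags and the map
between them. It begins with $\KK^\pi_0=\ZZ[\zz]$, and each term is a direct
sum of modules
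\[
 \Lambda^{a_1}F_1\otimes\dots\otimes\Lambda^{a_{n-1}}F_{n-1}\otimes
 \Lambda^{b_1}E_1^*\otimes\dots\otimes\Lambda^{b_{n-1}}E_{n-1}^*,
\]
indexed by labelings of a wiring diagram with $\ell(\pi)$ crossings.
\end{Theorem*}

See Proposition~\ref{p:terms} for the labelings and Theorem~\ref{thm:schubert}
for exactness. The nearest construction that we know for general $\pi$ is Sam's
Schubert complex \cite{Sam}. It is characteristic-free and has the same length,
but it resolves a different rank one Cohen--Macaulay module on
$\overline X_\pi$. For coordinate rings, Kummini, Lakshmibai, Sastry, and
Seshadri \cite{KLSS} resolved a class of Schubert singularities over
$\mathbb C$. They also pointed to the problem of globally resolving the structure
sheaves of Schubert varieties, which Corollary~\ref{cor:global} does in the
complete flag variety.

\subsection{One determinant at a time}

A geometric vertex decomposition \cite{KMY} simplifies a variety one
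coordinate at a time. Our induction proceeds one determinant at a time, and it
involves no degeneration.

\begin{Example}\label{ex:intro}
A square matrix $\varphi:F\to E$ of size $d$ defines an extension
$0\to E\otimes\OO(-1)\to\mathcal E\to F\otimes\OO(1)\to0$ on $\PP^1$. If
$\varphi$ is invertible then $\mathcal E$ is trivial, so
$(\Lambda\mathcal E)(-1)$ has no cohomology. If the image $H$ of $\varphi$ is a
hyperplane, then $\mathcal E=\OO(1)\oplus\OO(-1)\oplus(H\oplus H)\otimes\OO$, and
$H^1$ jumps to $\Lambda(H\oplus H)$. So taking cohomology imposes the equation
$\det\varphi=0$ and replaces $\Lambda(F\oplus E)$ by an exterior algebra of the
same shape, with $d-1$ in place of~$d$.
\end{Example}

Proposition~\ref{p:cross} carries out this step in families, inside a longer
chain of maps. Repeating it once for each inversion of $\pi$ produces
$\KK^\pi$. Arbitrary chains of maps are needed along the way, as in Fulton's
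universal Schubert polynomials \cite{Ful99}, and the successive hyperplanes form
a tower of Bott--Samelson type.

Our resolutions are not minimal in general, and we do not obtain closed formulae for
Betti numbers. Those are the dimensions of the homology of the complexes of
integer matrices obtained by setting $\zz=0$; see Corollary~\ref{cor:betti}.

\section{Recognizing a resolution}

We use the acyclicity lemma \cite{PS} in the following form. Let $\KK$ be a
complex of finite free modules over a noetherian ring, in degrees $0,\dots,c$.
If $\KK$ is exact away from the zero set of an ideal of grade at least $c$, then
$H_i(\KK)=0$ for $i>0$. Recall also that a bounded complex of vector bundles is
exact near a point if and only if its fiber at that point is exact.

Throughout, $\kk$ is an algebraically closed field of any characteristic.

\begin{Lemma}\label{l:field}
Let $I\subset\kk[\zz]$ be a prime of codimension $c$. Let $\KK$ be a complex of
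finite free modules in degrees $0,\dots,c$, with $\KK_0=\kk[\zz]$, whose fiber is
exact at each closed point outside $V(I)$. If the image $J$ of $\KK_1\to\KK_0$
is not the unit ideal, then $\KK$ resolves $\kk[\zz]/J$, and $J$ is $I$-primary.
\end{Lemma}

\begin{proof}
The acyclicity lemma shows that $\KK$ is a resolution. By the
Auslander--Buchsbaum formula, each associated prime of $J$ has codimension at
most $c$. It also contains $I$, so it equals~$I$.
\end{proof}

\begin{Lemma}\label{l:Z}
Let $I\subset\ZZ[\zz]$ be a homogeneous ideal, and let $\KK$ be a bounded graded
complex of finite free modules ending in $\KK_0=\ZZ[\zz]$. If $\KK\otimes\kk$
resolves $\kk[\zz]/I\kk[\zz]$ for every $\kk$, then $\KK\otimes R$ resolves
$R[\zz]/IR[\zz]$ for every commutative ring $R$.
\end{Lemma}

\begin{proof}
Each graded piece of $\KK$ is a complex of finite free abelian groups. By
universal coefficients, $H_i(\KK)=0$ for $i>0$, and $H_0(\KK)=\ZZ[\zz]/J$ is
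torsion-free. Since $I$ and $J$ agree over $\mathbb Q$, we get $I\subseteq J$.
The map $I\otimes\kk\to J\otimes\kk=J\kk[\zz]$ is surjective for every $\kk$, so
$I=J$ in each degree. Since $H_0(\KK)$ is flat over $\ZZ$, the resolution
survives base change to~$R$.
\end{proof}

\section{The three classical families}

\subsection{The auxiliary bundle}

Let $G$ be a split reductive group over $\ZZ$ with maximal torus $T$, and let $B$
be the Borel subgroup of negative roots. Let $P=LU^-\supseteq B$ be a parabolic
subgroup, with opposite unipotent radical $U^+$. A $P$-module $M$ gives a sheaf
$\LL(M)$ on $Y=G/P$. Its sections are the $M$-valued functions on open sets of
$G$ satisfying $f(gp)=p^{-1}f(g)$. Our reference is \cite{Jan}.

For each family we specify $G$, $P$, a $P$-module $M$ depending on the matrix
$\varphi$, and a root $\beta$ of $U^+$. In all cases $F$ has rank $n$, and
$A=\ZZ^a$.

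\smallskip\noindent\emph{Generic matrices.} Here $I=I_{r+1}$, with $a=m-r$ and
$b=n-r$ positive. Let $G=GL_{a+b}$, and let $P$ be block lower triangular with
blocks of sizes $a$ and $b$. Then $P$ acts on $F^{\oplus a}\oplus E^{\oplus b}$,
the lower left block acting through $\varphi$. Set
\[
 M=\Lambda(F^{\oplus a}\oplus E^{\oplus b})\otimes(\det A)^{-b},
 \qquad\beta=\varepsilon_a-\varepsilon_{a+1}.
\]

\smallskip\noindent\emph{Symmetric matrices.} Here $\varphi$ is a symmetric form on
$F$, and $I$ is generated by its minors of size $r+1\le n$. Set $a=n-r+1$ and
$G=\mathrm{Spin}_{2a}$. Take $P$ so that $L$ is the double cover of $GL(A)$ and
$U^-$ is the group of alternating forms on $A$. Set $h=n-r/2$ and
$\beta=\varepsilon_1+\varepsilon_2$.

\smallskip\noindent\emph{Alternating matrices.} Here $\varphi$ is an alternating form
on $F$, and $I$ is generated by its Pfaffians of size $2r+2\le n$. Set
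$a=n-2r-1$ and $G=\mathrm{Sp}_{2a}$. Take $P$ so that $L=GL(A)$ and $U^-$ is the
group of symmetric forms on $A$. Set $h=n-r$ and $\beta=2\varepsilon_1$.

\smallskip
In the last two cases, set
\[
 M=\Lambda(F\otimes A)\otimes(\det A)^{-h}.
\]
For $\psi\in U^-$, the form $\varphi\otimes\psi$ on $F\otimes A$ is alternating, so
it has divided powers in the exterior algebra of $(F\otimes A)^*$. Let $\psi$
act on $M$ by contraction with $\sum_j(\varphi\otimes\psi)^{(j)}$.

The dimension $c$ of $Y$ is $ab$, $\binom a2$, or $\binom{a+1}2$,
respectively. Over any field, $I$ is prime of codimension $c$
\cite{HE,Kut,KL}. Let $v$ generate the line $(\Lambda^nF)^{\otimes a}\subset M$.
Its weight $\lambda$ is $(r^a,0^b)$, $((r/2)^a)$, or $(r^a)$. The following
facts are read off from the definitions.
\begin{itemize}
\item[(i)] $\lambda$ is a dominant character of $P$, and
$\langle\lambda,\beta^\vee\rangle=r$.
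\item[(ii)] Some linear functional is positive on the roots of $U^+$ and attains
its maximum over the weights of $M$ only on the line of $v$. (Take
$(1^a,(-1)^b)$ in the first case and $(1^a)$ in the others.)
\item[(iii)] If the root subgroup of $-\beta$ acts by $t\mapsto\sum_jt^je^{(j)}$,
then the nonzero coordinates of $e^{(r+1)}v$ are, up to sign, the given
generators of $I$.
\end{itemize}

\subsection{The complex}

Filter $Y$ by the unions of the Schubert varieties of codimension at least $i$.
The cell $BwP/P$ is a coordinate subspace of the chart $wU^+P/P\cong\mathbb A^c$.
The coordinate attached to a root $\gamma$ of $U^+$ has weight $-w\gamma$, and it
vanishes on the cell exactly when $w\gamma>0$. The sheaf $\LL(M)$ is trivial on
the chart. Hence its local cohomology along a cell of codimension $i$ lies in
degree $i$ only. It is a direct sum of copies of $M$, one for each Laurent
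monomial whose exponents are negative exactly on the coordinates vanishing on the cell.

The connecting maps of the filtration make these modules into the
\dfn{Grothendieck--Cousin complex} \cite{Kem}, which occupies degrees
$0,\dots,c$. It computes $H^*(Y,\LL(M))$, commutes with change of base ring, and is
graded by the weights of $T$. Let $\CC$ be its summand of weight $w_0\lambda$,
where $w_0$ is the longest Weyl group element.

A monomial times a vector of weight $\kappa$ in $M$ has weight $w\kappa$ plus a
sum of positive roots. The multiplicities of these roots are the absolute values
of the exponents. So each $\CC^i$ is a finite direct sum of weight spaces of $M$.
On the open cell $w=w_0$, and (ii) shows that $\CC^0$ is generated by the single
section $\sigma$ given by $\sigma(\dot w_0u)=v$ for $u\in U^+$. Define
\[
 \KK=\Hom(\CC,\CC^0).
\]
This complex is natural in $\varphi$, hence equivariant and graded. Its terms
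are direct sums of tensor products of exterior powers of $F$ (and $E^*$).

In the generic case, $w_0\lambda=\mu$, and the cells are indexed by the sets
$\Sigma=w\{1,\dots,a\}$. The coordinates have weights
$\varepsilon_t-\varepsilon_s$ for $s\in\Sigma$ and $t\notin\Sigma$. The monomial with
exponents $\nu_{st}$ therefore contributes
$\bigotimes_s\Lambda^{k_s}F\otimes\bigotimes_t\Lambda^{l_t}E$ to $\CC$, where
$k_s-b-\sum_t\nu_{st}=\mu_s$ and $l_t+\sum_s\nu_{st}=\mu_t$. Dualizing gives
\eqref{eq:terms}.

\begin{Theorem}\label{thm:classical}
In each of the three families, $\KK$ is a free resolution of $\ZZ[\zz]/I$. It
remains a resolution after tensoring with any commutative ring.
\end{Theorem}

\begin{Example}
For maximal minors, $a=1$, and for $i\ge1$ formula \eqref{eq:terms} reads
\[
 \KK_i=\bigoplus_{l_1,\dots,l_{i-1}\ge1}\Lambda^{m+l_1+\dots+l_{i-1}}F\otimes
 \Lambda^{l_1}E^*\otimes\dots\otimes\Lambda^{l_{i-1}}E^*\otimes\Lambda^mE^* .
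\]
For submaximal minors of a square matrix, $a=b=2$, and the ranks are
$1$, $n^2+1$, $2n^2$, $n^2+1$, $1$. The minimal resolution \cite{GN} has ranks
$1$, $n^2$, $2n^2-2$, $n^2$, $1$.
\end{Example}

The main point in the proof is a vanishing statement.

\begin{Proposition}\label{p:vanish}
If $\varphi$ is a matrix over $\kk$ outside $V(I)$, then $H^*(Y,\LL(M))=0$.
\end{Proposition}

\begin{proof}
Let $s$ be the rank of $\varphi$, and split $\varphi$ into a nondegenerate part,
on a subspace $F'\subseteq F$ of dimension $s$, and a zero part. This factors $M$
as $M'\otimes M''$, where $M'=\Lambda(F'^{\,\oplus(a+b)})$ in the generic case
and $M'=\Lambda(F'\otimes A)\otimes(\det A)^{-s/2}$ in the others.

The $P$-module $M'$ extends to $G$. This is clear in the generic case. In the
others, $F'$ is an orthogonal sum of hyperbolic planes and, for symmetric
$\varphi$, of lines. A plane contributes
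$\Lambda(A\oplus A)\otimes(\det A)^{-1}\cong\Lambda(A\oplus A^*)$. Under this
isomorphism, contraction in the second copy of $A$ becomes multiplication, and we
obtain the exterior algebra of the standard representation. A line contributes
$\Lambda A\otimes(\det A)^{-1/2}$, the spin representation. Hence $\LL(M')$ is a
trivial bundle.

Cohomology is unchanged by pulling back to $G/B$, where $\LL(M'')$ is filtered by
line bundles. So it suffices to show that $H^*(G/B,\LL(\kappa))=0$ for each
weight $\kappa$ of $M''$. Let $\rho$ be as in the table below. By the strong
linkage principle \cite[II.6.13]{Jan}, if $\kappa'$ is the highest weight of a
composition factor of this cohomology, then $\kappa'+\rho$ is less than or equal
to the dominant conjugate of $\kappa+\rho$. Thus the strictly dominant weight
$\kappa'+\rho$ lies in the convex hull of the Weyl orbit of $\kappa+\rho$.

In the generic case $s\ge r+1$, so the first $a$ entries of $\kappa$ lie in
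$[-b,-1]$ and the last $b$ lie in $[0,a-1]$. In the other cases all entries lie in
$[s/2-h,\,n-s/2-h]$. This interval is contained in $[\frac32-a,-\frac12]$ for
symmetric $\varphi$, and in $[-a,-1]$ for alternating $\varphi$, where
$s\ge2r+2$. Adding $\rho$ gives the third column of the table. The last column
holds for every strictly dominant weight~$x$.
\[
\begin{array}{c|c|c|c}
 G&\rho&\text{entries of }\kappa+\rho&x\text{ strictly dominant}\\\hline
 GL_{a+b}&(a+b-1,\dots,0)&[0,\,a+b-2]&x_1-x_{a+b}\ge a+b-1\\
 \mathrm{Spin}_{2a}&(a-1,\dots,0)&[\frac32-a,\,a-\frac32]&x_1\ge a-1\\
 \mathrm{Sp}_{2a}&(a,\dots,1)&[1-a,\,a-1]&x_1\ge a
\end{array}
\]
In each row, $\kappa+\rho$ lies in a Weyl-invariant cube that contains no strictly
dominant weight. So there is no composition factor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
By Lemma~\ref{l:Z} we may work over $\kk$. Let $J$ be the image of
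$\KK_1\to\KK_0$. For a $\kk[\zz]$-algebra $R$, we have $JR=0$ if and only if
$\sigma$ extends to a global section of $\LL(M\otimes R)$.

At $\varphi=0$ the line of $v$ is a $P$-submodule. Since $\lambda$ is dominant,
$\LL(\lambda)$ has a nonzero global section of weight $w_0\lambda$, and this
section restricts to a nonzero multiple of $\sigma$. Hence $J$ is not the unit ideal.
By Proposition~\ref{p:vanish} and Lemma~\ref{l:field}, the complex $\KK$ resolves
$\kk[\zz]/J$, and $J\subseteq I$.

Now take $R=\kk[\zz]/J$, so that $\sigma$ extends. Pull it back to the function
$f(g)=\sigma(\dot w_0g)$ on the group $SL_2$ attached to $\beta$. This function
equals $v$ on the upper unitriangular matrices. From
$\mat0{-1}1t=\mat1{-1/t}01\mat{1/t}01t$ and (i) we obtain
\[
 f\mat0{-1}1t=\mat10{-1/t}1\mat t00{1/t}v=\sum_j(-1)^jt^{r-j}e^{(j)}v .
\]
This is a polynomial in $t$, so $e^{(r+1)}v=0$ over $R$. By (iii),
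$I\subseteq J$.
\end{proof}

Setting $\zz=0$ describes the syzygies in every characteristic, on a variety
that depends only on the coranks.

\begin{Corollary}\label{cor:betti}
Let $M_0$ be the fiber of $M$ at $\varphi=0$ over $\kk$. Then
$\operatorname{Tor}_i^{\kk[\zz]}(\kk[\zz]/I,\kk)$ is dual to the $w_0\lambda$
weight space of $H^i(Y,\LL(M_0))$.\qed
\end{Corollary}

\section{Chains and crossings}

Here we develop the inductive step of Example~\ref{ex:intro}. This section and
the next do not depend on the previous one, apart from the notation $\LL$.

\subsection{A two-term Demazure functor}

A \dfn{chain} over a scheme $U$ is a sequence of maps of vector bundles
$X=(X_1\to\dots\to X_N)$. Write $d=(d_1,\dots,d_N)$ for the ranks, and
$\varphi_{ji}:X_i\to X_j$ for the composite when $i\le j$. From now on
$B=B_N$ is the group of invertible lower triangular $N\times N$ matrices, and a
\dfn{$B$-module} is a quasicoherent sheaf on $U$ with an $\OO_U$-linear action of
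this group scheme. Letting $g\in B$ send $x\in X_i$ to
$\sum_{j\ge i}g_{ji}\varphi_{ji}(x)$ makes
\[
 \Lambda X:=\Lambda(X_1\oplus\dots\oplus X_N)
\]
a $B$-module. Its summand of weight $\kappa\in\ZZ^N$ is
$\bigotimes_i\Lambda^{\kappa_i}X_i$.

Fix $i<N$, and place $2\times2$ matrices in rows and columns $i,i+1$ of the
identity matrix. They generate, together with $B$, a parabolic subgroup $P_i$ with
$P_i/B=\PP^1$. This line has the charts $\xi(u)=\mat1u01$ and
$\eta(t)=\mat011t$, where $t=1/u$. The group $B$ fixes the point $u=0$.

For a $B$-module $M$, consider the sheaf $\LL(M\otimes\varepsilon_i^{-1})$ on
$\PP^1\times U$, where $\varepsilon_i(g)=g_{ii}$. Its sections on the second chart
and its local cohomology at $u=0$ are the $B$-modules
\[
 D_i^0M=M[t]\qquad\text{and}\qquad D_i^1M=M[u,u^{-1}]/M[u].
\]
Taking the polar part at $u=0$ gives a $B$-map $\partial:D_i^0M\to D_i^1M$. Its
kernel and cokernel are $H^0$ and $H^1$ along $\PP^1$, as one sees from the \v Cech
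complex of the two charts.

All of this is explicit. Write $\mat10t1=\sum_st^se^{(s)}$ on $M$, and let
$v\in M$ have weight $(k,l)$ in positions $i,i+1$. Since
$\eta(1/u)=\xi(u)\mat10{-1/u}1\mat{-u}00{1/u}$, we have
\begin{equation}\label{eq:partial}
 \partial(t^jv)=\sum_{s\ge\max(0,\,k-l-j)}(-1)^{k+s-1}\,u^{k-l-j-s-1}\,e^{(s)}v .
\end{equation}
If $g\in B$ and the $2\times2$ block of $g^{-1}$ is $\mat\alpha0\gamma\delta$, then
$g$ acts on the two terms by
\begin{equation}\label{eq:action}
\begin{aligned}
 (gf)(t)&=\eta(t)^{-1}g\,\eta(t')\cdot f(t'),& t'&=(\gamma+\delta t)/\alpha,\\
 (gf)(u)&=\xi(u)^{-1}g\,\xi(u')\cdot f(u'),& u'&=\alpha u/(\gamma u+\delta).
\end{aligned}
\end{equation}
The matrices on the right lie in $B$ and act on $M\otimes\varepsilon_i^{-1}$. The
second line is expanded in powers of $u$. In particular, for $j\ge0$ the weights in
positions $i,i+1$ are
\begin{equation}\label{eq:weights}
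 (l+j,\,k-1-j)\ \text{ for }t^jv,\qquad(k+j,\,l-1-j)\ \text{ for }u^{-1-j}v,
\end{equation}
and the other positions are unchanged.

\subsection{Imposing one determinant}

Suppose that $d_i=d_{i+1}\ge1$. Let $\tau:Z\to U$ be the scheme of hyperplanes
$H\subset X_{i+1}$ that contain the image of $X_i$, and set $Q=X_{i+1}/H$, with
trivial $B$-action. Over $Z$ we have the chain
\[
 X'=(\dots\to X_{i-1}\to H=H\to X_{i+2}\to\cdots).
\]

\begin{Proposition}\label{p:cross}
Assume one of the following.
\begin{itemize}
\item[(a)] The map $\varphi_{i+1,i}$ has corank at most $1$ everywhere, and its
determinant is a nonzerodivisor.
\item[(b)] $U$ is the affine space over $\kk$ of all chains
$\kk^{d_1}\to\dots\to\kk^{d_N}$, and $X$ is the universal chain.
\end{itemize}
Then $R^j\tau_*(\Lambda X'\otimes Q)=0$ for $j>0$, and there is an exact sequence
of $B$-modules
\[
 0\to D_i^0\Lambda X\xrightarrow{\ \partial\ }D_i^1\Lambda X\to
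 \tau_*(\Lambda X'\otimes Q)\to0 .
\]
\end{Proposition}

\begin{proof}
We first construct the last map. Over $Z$, let $X''$ be obtained from $X$ by
replacing only $X_i$ with $H$. There is a map of chains $\tau^*X\to X''$. Also, $X'$
is a subchain of $X''$, with quotient $Q$ in position $i+1$. Contraction with this
quotient gives $B$-maps
\[
 \tau^*\Lambda X\to\Lambda X''\to\Lambda X'\otimes Q\otimes\varepsilon_{i+1}.
\]
Because $X'$ contains the identity map $H=H$, the action of $B$ on $\Lambda X'$
extends to $P_i$. Moreover, $\LL(\varepsilon_{i+1}\varepsilon_i^{-1})$ is the
canonical bundle of $\PP^1$. So twisting by $\varepsilon_i^{-1}$ and taking $H^1$
gives a $B$-map
\[
 \theta:\operatorname{coker}\partial\to\tau_*(\Lambda X'\otimes Q).
\]
It remains to prove statements about the underlying sheaves. The maps $\partial$
and $\theta$ depend only on the action of the $2\times2$ block, which is trivial
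on $X_j$ for $j\ne i,i+1$. These summands just contribute a locally free tensor
factor. We may therefore assume $N=2$ and $i=1$, using flat base change in
case~(b). Write $\Delta$ for the determinant of $\varphi=\varphi_{21}$.

\smallskip
(a) Locally $\varphi$ is the direct sum of an identity map and multiplication by
$\Delta$, and $\tau$ is the inclusion of $V(\Delta)$. The identity summand
contributes a $GL_2$-module, which comes out of the cohomology as a tensor factor.
So we may assume $d_1=d_2=1$. Then $\Lambda^0$ and $\Lambda^2$ give line bundles
of degree $-1$, with no cohomology. The bundle given by $\Lambda^1$ is an extension
of $X_1\otimes\OO$ by $X_2\otimes\omega_{\PP^1}$. By \eqref{eq:partial}, its
connecting map is $\pm\varphi$. Hence $H^0=0$ and $H^1=X_2/\varphi X_1=\tau_*Q$,
the last identification being~$\theta$.

\smallskip
(b) Here $Z$ is a vector bundle over the projective space $\PP$ of hyperplanes in
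$X_2$. Inside $U\times\PP$ it is resolved by a Koszul complex with terms
$\Lambda^jX_1\otimes Q^{-j}$, where $Q=\OO(1)$. Each bundle
$\Lambda^kH=\Omega^k(k)$ is $1$-regular, so $\Lambda^kH\otimes\Lambda^lH$ is
$2$-regular. (Regularity is subadditive on tensor products of vector bundles; the
proof in \cite[Proposition~1.8.9]{Laz} is valid over any field.) Therefore
\[
 H^s(\PP,\Lambda^kH\otimes\Lambda^lH\otimes Q^{1-j})=0\qquad\text{for }s>j\ge0,
\]
which gives the vanishing of the higher direct images.

The open set $U^\circ$ where the corank is at most $1$ has complement of
codimension at least $4$, and part (a) applies there. The kernel of $\partial$ is
torsion-free and vanishes on $U^\circ$, so it is zero. The coherent sheaf
$\mathcal M=\operatorname{coker}\partial$ thus has projective dimension at most
$1$. Its associated points have codimension at most $1$ and so lie in $U^\circ$.
It follows that $\theta$ is injective.

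Suppose that $\theta$ is not surjective, and localize at a generic point of the
support of its cokernel. This point has codimension at least $4$; let $K$ be its
residue field. The target of $\theta$ is torsion-free on the hypersurface
$V(\Delta)$, because $Z$ is integral and maps onto that hypersurface. So it receives
no nonzero map from $K$, and
\[
 0\ne\Hom(K,\operatorname{coker}\theta)\hookrightarrow
 \operatorname{Ext}^1(K,\mathcal M).
\]
But $\mathcal M$ has depth at least $3$ at this point, a contradiction.
\end{proof}

\subsection{Schedules}

For $\kappa,d\in\ZZ^N$, write $\kappa\preceq d$ if
$\kappa_1+\dots+\kappa_j\le d_1+\dots+d_j$ for all $j$. The action of $B$ cannot
increase these partial sums. So the weight spaces with $\kappa\preceq d$ in a
$B$-module $M$ span a submodule $M_{\preceq d}$, and $M\mapsto M_{\preceq d}$ is
exact.

We allow two \dfn{moves} on a sequence of ranks $d$, each with an associated
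functor.
\begin{itemize}
\item \emph{Cross at $i$.} This requires $d_i=d_{i+1}\ge1$ and lowers both by $1$,
giving a sequence $d'$. The functor sends $M$ to the complex
$(D_i^0M\to D_i^1M)_{\preceq d'}$, in degrees $0$ and~$1$.
\item \emph{Delete position $i$ with label $k$.} This removes the entry $d_i$. The
functor takes the sum of the weight spaces with $\kappa_i=k$, as a module for
the subgroup $B_{N-1}$ that omits row and column~$i$.
\end{itemize}
The second functor sends $\Lambda X$ to $\Lambda^kX_i\otimes\Lambda\widehat X$, where
$\widehat X$ is the chain with $X_i$ omitted.

A \dfn{schedule} is a sequence of moves that turns $d$ into the empty sequence.
Apply the functors to $M$ in order and take the total complex; call the result
$\CC(M)$. If there are $c$ crossings, then $\CC(M)$ lies in degrees $0,\dots,c$.
Its differential is determined by \eqref{eq:partial} and \eqref{eq:action}. Each
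term is a direct sum of weight spaces of $M$. Each weight space occurs finitely
often, because truncation bounds the index $j$ in \eqref{eq:weights}.

The formulae are defined over $\ZZ$ and use nothing but the action of $B$. Hence
$\CC$ is a complex of exact functors that commutes with pullback, with direct
image, and with tensoring by a sheaf carrying the trivial action.

\begin{Corollary}\label{cor:step}
Suppose that a schedule starts with a crossing, and let $\CC'$ come from the
remaining moves. Under either hypothesis of Proposition~\ref{p:cross}, there is a
quasi-isomorphism
\[
 \CC(\Lambda X)\simeq R\tau_*\big(\CC'(\Lambda X')\otimes Q\big)[-1].
\]
\end{Corollary}

\begin{proof}
Every weight of $\Lambda X'$ is $\preceq d'$, so truncating the exact sequence of
Proposition~\ref{p:cross} leaves its last term unchanged. Applying $\CC'$ gives
$\CC(\Lambda X)\simeq\tau_*(\CC'(\Lambda X')\otimes Q)[-1]$. The terms of
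$\CC'(\Lambda X')\otimes Q$ are sums of weight spaces of $\Lambda X'\otimes Q$, so
they have no higher direct images.
\end{proof}

Say that a chain of vector spaces over $\kk$ \dfn{follows} a schedule if the moves
can be performed on the chain itself. A deletion replaces $X$ by $\widehat X$. A
crossing requires a choice of hyperplane $H\subset X_{i+1}$ containing the image of
$X_i$, and it replaces $X$ by~$X'$.

\begin{Corollary}\label{cor:support}
If a chain $X$ over $\kk$ does not follow a schedule, then $\CC(\Lambda X)$ is
exact.
\end{Corollary}

\begin{proof}
Use induction on the number of moves. The step for a deletion is immediate. For a
crossing, view $X$ as a point $x$ of the space $U$ in
Proposition~\ref{p:cross}(b). No chain $X'$ at a closed point of $\tau^{-1}(x)$
follows the remaining moves. By induction, $\CC'(\Lambda X')$ is exact near
$\tau^{-1}(x)$. Since $\tau$ is proper, Corollary~\ref{cor:step} shows that the
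universal complex is exact near~$x$.
\end{proof}

\section{Schubert determinantal ideals}

\subsection{The schedule of a permutation}

As in Section~\ref{sub:schub}, an $n\times n$ matrix determines a chain
\begin{equation}\label{eq:chain}
 X=(F_0\to F_1\to\dots\to F_{n-1}\to E_{n-1}\to\dots\to E_1\to E_0)
\end{equation}
with ranks $(0,1,\dots,n-1,n-1,\dots,1,0)$. Given $\pi\in S_n$, set
$p=\pi^{-1}(n)$, and let $\pi'\in S_{n-1}$ be obtained by erasing $n$ from the
one-line notation of $\pi$. The \dfn{schedule of $\pi$} is defined recursively.
\begin{enumerate}
\item Cross at $n,n+1,\dots,2n-p-1$, in this order.
\item Delete position $2n-p$ with label $p-1$, and then delete the entry that came
just after it with label $0$.
\item The ranks are now $(0,\dots,n-2,n-2,\dots,0)$. Continue with the schedule
of~$\pi'$.
\end{enumerate}
Since $\ell(\pi)=\ell(\pi')+n-p$, there are $\ell(\pi)$ crossings in all. Let
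$\CC_\pi=\CC(\Lambda X)$, and define
\[
 \KK^\pi=\Hom(\CC_\pi,\CC_\pi^0).
\]

Draw the schedule as a wiring diagram, with one strand starting at each entry of
\eqref{eq:chain}. In step (1) the strand $F_{n-1}$ moves to the right, across
$E_{n-1},\dots,E_p$. In step (2) it ends, together with $E_{p-1}$. The crossings cut
the strands into segments. A \dfn{labeling} gives each segment an integer and each
crossing a type, $0$ or $1$, subject to the following rules.
\begin{itemize}
\item The strand $F_q$ starts with a label $k_q\in[0,q]$, and $E_j$ starts with a
label $l_j\in[0,j]$. Each strand ends with the label of its deletion.
\item Let the labels at a crossing, read from left to right, be $(k,l)$ before and
$(k',l')$ after. Then $k'+l'=k+l-1$. Type $0$ requires $k'\ge l$, and type $1$
requires $k'\ge k$.
\item After each crossing, the sequence of labels is $\preceq$ the sequence of ranks.
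\end{itemize}
The \dfn{degree} of a labeling is its number of crossings of type $1$.

\begin{Proposition}\label{p:terms}
The bundle $\CC_\pi^0$ is $\bigotimes_q\Lambda^qF_q$, and
\[
 \KK^\pi_i=\bigoplus_{\text{\rm labelings of degree }i}\
 \bigotimes_q\Lambda^{q-k_q}F_q\otimes\bigotimes_j\Lambda^{l_j}E_j^* .
\]
\end{Proposition}

\begin{proof}
By \eqref{eq:weights}, each labeling of degree $i$ contributes one summand
$\bigotimes_q\Lambda^{k_q}F_q\otimes\bigotimes_j\Lambda^{l_j}E_j$ to $\CC^i_\pi$. It
remains to find the labelings of degree $0$. At every crossing an $E$-strand enters
on the right, so type $0$ says that its label weakly increases. This label starts
out nonnegative and ends at $0$, so it is $0$ throughout. The label of an
$F$-strand then drops by $1$ at each crossing, as does its rank. The two agree at
the end, so they agree throughout. These labels satisfy all the rules, and they
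have $k_q=q$.
\end{proof}

\begin{Example}
For $\pi=312$ we have $I_\pi=\langle z_{11},z_{12}\rangle$. There are two crossings,
and each choice of types admits one labeling. The complex is
\[
 0\to\Lambda^2F_2\otimes E_2^*\otimes E_1^*\to
 (F_2\otimes E_1^*)\oplus(\Lambda^2F_2\otimes\Lambda^2E_2^*)\to\ZZ[\zz].
\]
For $\pi=1432$ the ideal is generated by the $2\times2$ minors of a $3\times3$ matrix
that avoid its southeast corner. The complex has ranks $1,7,25,19$, whereas the
Betti numbers are $1,5,5,1$.
\end{Example}

\subsection{Exactness}

\begin{Theorem}\label{thm:schubert}
For every $\pi\in S_n$, the complex $\KK^\pi$ of the generic matrix is a free
resolution of $\ZZ[\zz]/I_\pi$, of length $\ell(\pi)$. It remains a resolution after
tensoring with any commutative ring.
\end{Theorem}

The proof needs two lemmas. The first locates the support of $\KK^\pi$, and the second
controls its multiplicity.

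\begin{Lemma}\label{l:rank}
Let \eqref{eq:chain} be any chain over $\kk$ with the stated ranks. If it follows the
schedule of $\pi$, then $\rank(F_q\to E_j)\le r^\pi_{jq}$ for all $j,q\le n-1$.
\end{Lemma}

\begin{proof}
Step (1) produces hyperplanes $H_{j-1}\subset E_j$ for $p\le j\le n-1$, each
containing the image of $F_{n-1}$. This settles $q=n-1$, because $r^\pi_{j,n-1}$ is
$j-1$ for $j\ge p$ and $j$ for $j<p$.

After step (2), the chain has $E'_j=H_j$ for $p-1\le j\le n-2$ and $E'_j=E_j$ for
$j\le p-2$. By induction it satisfies the inequalities for $\pi'$. Let $q\le n-2$.
If $j\ge p$, then $F_q\to E_j$ factors through $E'_{j-1}$, and
$r^\pi_{jq}=r^{\pi'}_{j-1,q}$. If $j<p$ and $j\le n-2$, then it factors through
$E'_j$, and $r^\pi_{jq}=r^{\pi'}_{jq}$. In the remaining case $j=n-1$ and $p=n$, so
$r^\pi_{jq}=q$ and there is nothing to prove.
\end{proof}

\begin{Lemma}\label{l:slice}
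There is a morphism $\mathbb A^{\ell(\pi)}\to GL_n$ over $\kk$, taking the origin to the
permutation matrix of $\pi$, along which $\CC_\pi$ pulls back to a complex
quasi-isomorphic to $\kk[-\ell(\pi)]$, where $\kk$ is the residue field of the origin.
\end{Lemma}

\begin{proof}
The case $n=1$ is trivial. Let $z'$ be the matrix constructed for $\pi'$, and index its
rows by $\{1,\dots,n\}\smallsetminus\{p\}$. Take new coordinates
$c_{p+1},\dots,c_n$. Insert $\sum_{h>p}c_h\cdot(\text{row }h)$ as row $p$, and then
append the $p$th standard basis vector as column $n$. The resulting matrix is
invertible, and it has the required value at the origin.

For $p\le j\le n$, let $V_j$ be the space with coordinates $v_h$, where $h\le j$ and
$h\ne p$. The matrix $z'$ identifies $F_{n-1}$ with $V_n$. We follow the crossings with
$E_j$ for $j=n-1,\dots,p$. Suppose that we have reached the locus where $c_h=0$ for all
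$h>j+1$, and that the moving strand carries $V_{j+1}$. Its map to $E_j$ keeps the
coordinates $v_h$ with $h\le j$ and sets
\[
 v_p=\sum_{p<h\le j+1}c_hv_h .
\]
This map has corank at most $1$ and determinant $\pm c_{j+1}$, so
Proposition~\ref{p:cross}(a) applies. On $Z=V(c_{j+1})$ the hyperplane $H$ is the
image, and forgetting $v_p$ identifies it with $V_j$. So the description persists at
the next crossing.

After step (2) we are on the locus where all $c_h$ vanish. The chain there is
\[
 F_0\to\dots\to F_{n-2}\to V_{n-1}\to\dots\to V_p\to E_{p-2}\to\dots\to E_0,
\]
which is the chain of $z'$. The two deletions and the factors $Q$ only tensor the
complex by trivial line bundles. Apply Corollary~\ref{cor:step} at each of the $n-p$
crossings, and use induction on~$n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:schubert}]
The complex is natural in the chain, so it is graded. By Lemma~\ref{l:Z} we may
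work over $\kk$. Set $c=\ell(\pi)$. By Proposition~\ref{p:terms}, $\KK^\pi_0=\kk[\zz]$;
let $J$ be the image of $\KK^\pi_1$ in it.

The rank conditions with $j=n$ or $q=n$ hold for every matrix. So Lemma~\ref{l:rank} and
Corollary~\ref{cor:support} show that the fibers of $\KK^\pi$ are exact outside
$\overline X_\pi$.

Dualizing Lemma~\ref{l:slice}, we find that the pullback of $\KK^\pi$ to $\mathbb A^c$
resolves the residue field of the origin. Thus $J$ pulls back to the maximal ideal of
the origin. In particular $J$ is not the unit ideal. By Lemma~\ref{l:field}, $\KK^\pi$
resolves $\kk[\zz]/J$, and $J$ is $I_\pi$-primary.

The same pullback shows that $J$ contains $c$ functions whose differentials are
independent at the permutation matrix. As $J$ has codimension $c$, its zero scheme is
smooth at that point. A primary ideal that is reduced at one point of its zero set is
prime. Hence $J=I_\pi$.
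\end{proof}

\section{Degeneracy loci and Grothendieck polynomials}

\begin{Corollary}\label{cor:global}
Let $F_1\subset\dots\subset F_n\to E_n\twoheadrightarrow\dots\twoheadrightarrow E_1$ be a
map of completely flagged vector bundles on a Cohen--Macaulay noetherian scheme. Let
$\Omega_\pi$ be the subscheme defined by the conditions
$\rank(F_q\to E_p)\le r^\pi_{pq}$. If $\Omega_\pi$ has codimension $\ell(\pi)$, then
$\KK^\pi$ is a locally free resolution of $\OO_{\Omega_\pi}$.

In particular, in any characteristic, each Schubert variety in the variety of complete
flags has a resolution, of length equal to its codimension, by direct sums of tensor
products of exterior powers of the tautological subbundles.
\end{Corollary}

\begin{proof}
The complex is defined for any chain, so it exists globally. Locally it is pulled back
from the generic matrix. By Theorem~\ref{thm:schubert} it has $H_0=\OO_{\Omega_\pi}$ and
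is exact away from $\Omega_\pi$. Now apply the acyclicity lemma. For the last statement,
take the $F_q$ to be tautological and the $E_p$ to be constant.
\end{proof}

Give $z_{pq}$ the weight $x_p/y_q$. The numerator of the Hilbert series of
$\kk[\zz]/I_\pi$ is then the double Grothendieck polynomial $\mathcal G_\pi$
\cite[Theorem~A]{KM}. Taking the Euler characteristic of $\KK^\pi$ expands it in
elementary symmetric polynomials.

\begin{Corollary}
For every $\pi\in S_n$,
\[
 \mathcal G_\pi(\mathbf x,\mathbf y)=\sum_{\text{\rm labelings}}(-1)^{\mathrm{degree}}
 \prod_{j=1}^{n-1}e_{l_j}(x_1,\dots,x_j)
 \prod_{q=1}^{n-1}e_{q-k_q}(y_1^{-1},\dots,y_q^{-1}).
\]
\end{Corollary}

For vexillary $\pi$, this sum must equal the sum over flagged set-valued tableaux in
\cite{KMY}. We do not know a combinatorial proof of that identity.

\end{document}
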